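\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\claim}[1]{\medskip\noindent{\bfseries Claim #1: }}

\title{Repeated angles with transcendental tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an angle with transcendental tangent occurs only $O(n^2)$ times among $n$ points in the plane, which is best possible. Pach and Sharir proved the bound $O(n^2\log n)$ for every angle in 1992, and it has been open whether their bound is always sharp. Together with the known constructions for algebraic tangents, our result determines the order of growth for every angle. The proof applies the Szemer\'edi--Trotter theorem inside the translates of a small box, a step resembling Currier's analysis of number field grids, with the boxes defined by a non-archimedean absolute value.
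\end{abstract}
\maketitle

\section{Introduction}

An \emph{occurrence} of an angle $\alpha\in(0,\pi)$ in a pointset $P\subset\RR^2$ is a triple $(q,p,q')$ of distinct points of $P$ with $\angle qpq'=\alpha$. Let $f_\alpha(n)$ be the largest number of occurrences of $\alpha$ in a set of $n\ge 3$ points. In 1992, Pach and Sharir \cite{PASH} proved the following.

\begin{theorem}[Pach--Sharir]\label{thm:ps}
For every $\alpha\in(0,\pi)$ we have $f_\alpha(n)=O(n^2\log n)$.\footnote{The constants in $O$, $\Omega$ and $\Theta$ are absolute unless a subscript indicates otherwise.}
\end{theorem}

They also showed, using lattice grids, that this is sharp for the right angle and whenever $\tan\alpha=a\sqrt m/b$ with $a,b,m$ positive integers. Whether it is sharp for every angle was left open, and appears as Problem 6 in Section 6.2 of the book of Brass, Moser and Pach \cite{BRMOPA}. The strongest result on this problem so far is due to Aires \cite{AI}, who replaced the lattice by a grid coming from a number field.

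\begin{theorem}[Aires]\label{thm:aires}
If $\tan\alpha$ is algebraic, then $f_\alpha(n)=\Omega_\alpha(n^2\log n)$.
\end{theorem}

These constructions cover countably many angles, and Aires points out that the case of a transcendental tangent remains open. For any angle, one obtains $\Omega(n^2)$ occurrences by taking the common endpoint of two rays and dividing the other points evenly between the rays. Our main result is that in the open case one cannot do better.

\begin{theorem}\label{thm:main}
If $\tan\alpha$ is transcendental, then $f_\alpha(n)=\Theta(n^2)$, with constants that do not depend on $\alpha$.
\end{theorem}

Combining this with the results of \cite{AI,PASH}, we find that for every $\alpha\in(0,\pi)$,
$$
f_\alpha(n)=\begin{cases}\Theta_\alpha(n^2\log n)&\text{if $\cos\alpha$ is algebraic,}\\ \Theta(n^2)&\text{if $\cos\alpha$ is transcendental.}\end{cases}
$$
This resembles the theorem of Laczkovich and Ruzsa \cite{LARU} that a finite pattern can have $\Omega(n^2)$ similar copies among $n$ points exactly when its cross-ratios are algebraic.

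The logarithm in Theorem \ref{thm:ps} comes from \emph{$r$-rich lines}, meaning lines through at least $r$ points of $P$. For each power of two $r\le n^{1/2}$, the Szemer\'edi--Trotter theorem allows $O(n^2)$ occurrences of $\alpha$ between lines having about $r$ points each. That theorem can be sharp for all these $r$ at once: this is so for the square integer grid, and for the number field grids of Guth and Silier \cite{GUSI} and of Currier \cite{CU}. To remove the logarithm, then, we have to show that the rich lines of a nearly extremal configuration seldom meet at a given transcendental angle, with a saving that is summable over $r$.

It is convenient to state this in $\CC^2$, where a rotation can be made to act on slopes by multiplication. Let $\theta\in\CC$ be transcendental and let $P\subset\CC^2$ be finite. A \emph{corner} is a pair $(p,s)$ with $p\in P$ and $s\in\CC\setminus\{0\}$. Its \emph{apex} is $p$, and its \emph{first} and \emph{second sides} are the lines through $p$ of slopes $s$ and $\theta s$. A corner is \emph{$r$-rich} if both of its sides are. For $2\le r\le n^{1/2}$, Szemer\'edi--Trotter bounds the number of $r$-rich corners by $O(n^2/r^2)$. We improve this as follows.

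\begin{theorem}\label{thm:corners}
There is an absolute constant $c>0$ with the following property. Let $\theta\in\CC$ be transcendental, let $P$ be a set of $n$ points in $\CC^2$, let $2\le r\le n^{1/2}$, and put $\rho=\min\{r,n/r^2\}$. Then the number of $r$-rich corners is
$$O\left(\frac{n^2}{r^2}\,e^{-c\sqrt{\log\rho}}\right).$$
\end{theorem}

One step of our proof resembles the method of Currier \cite{CU}. To count rich lines in a number field grid, he takes disjoint translates of a small box, applies an incidence theorem in each, and adds up the results. We carry out a similar local count on an unknown pointset, in order to force structure on it. Such a pointset does not come with any boxes, so we build them from a non-archimedean absolute value adapted to $\theta$.

Several other ingredients have been used before. Valuations enter plane geometry in Monsky's theorem \cite{MO}, and incidence theory in, for example, the work of Bays and Martin \cite{BAMA}. Passing from three small projections to a small sumset is a standard step, as in \cite{BOKATA}. Playing a Freiman-type theorem against a transcendental number goes back to the work of Konyagin and \L aba \cite{KOLA} and Sanders \cite{SA} on sums of dilates, where the function $e^{c\sqrt{\log n}}$ also appears; see \cite{COLI}. The Freiman-type theorem we use is that of Gowers, Green, Manners and Tao \cite{GGMT}. It was recently applied, in a different way, to the problem of distinct angles by Bhowmick, Roche-Newton and Warren \cite{BHROWA}.

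\section{Preliminaries}\label{sec:prelim}

Here we collect our tools and deduce Theorem \ref{thm:main} from Theorem \ref{thm:corners}. We first fix the absolute value.

\begin{definition}\label{def:abs}
Given a transcendental $\theta\in\CC$, let $\|\cdot\|:\CC\to[0,\infty)$ be a function that vanishes only at $0$ and satisfies
$$\|zw\|=\|z\|\,\|w\|,\qquad \|z+w\|\le\max\{\|z\|,\|w\|\},\qquad \|\theta\|=2,$$
as well as $\|z\|=1$ for every nonzero rational $z$. A \emph{disc} is a set of the form $\{z:\|z-z_0\|<a\}$ (\emph{open}) or $\{z:\|z-z_0\|\le a\}$ (\emph{closed}), where $a>0$.
\end{definition}

Such a function exists. Extend $\theta$ to a transcendence basis of $\CC$ over $\QQ$, and let $F$ be the field generated by the other basis elements. Put $\|f(\theta)/g(\theta)\|=2^{\deg f-\deg g}$ for nonzero polynomials $f,g$ over $F$, and extend this absolute value from $F(\theta)$ to its algebraic extension $\CC$ (see \cite[Chapter XII]{LA}). We will freely use the usual ultrametric facts: $\|z+w\|=\max\{\|z\|,\|w\|\}$ when $\|z\|\ne\|w\|$, every element of a disc is a center of it, and two discs are nested or disjoint.

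Write $I(A,B)$ for the number of incidences between a set of points $A$ and a set of lines $B$. We need the Szemer\'edi--Trotter theorem \cite{SZTR} in its complex form.

\begin{theorem}[T\'oth \cite{TO}, Zahl \cite{ZA}]\label{thm:szt}
For finite sets $A$ of points and $B$ of lines in $\CC^2$, we have $I(A,B)=O(|A|^{2/3}|B|^{2/3}+|A|+|B|)$.
\end{theorem}

In particular, if $t>1$ and every line of $B$ contains at least $t$ points of $A$, then
\begin{equation}\label{eq:rich}
I(A,B)=O(|A|^2/t^2+|A|).
\end{equation}
For large $t$ this follows from $|B|\le I(A,B)/t$, and for bounded $t$ from counting pairs of points.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:corners}]
The lower bound was given in the introduction. For the upper bound, let $P\subset\RR^2$ have $n$ points. The number $\theta=e^{2i\alpha}=(1+i\tan\alpha)/(1-i\tan\alpha)$ is transcendental. Embed $\RR^2$ in $\CC^2$ by $(x,y)\mapsto(x-iy,x+iy)$. A line with direction $(\cos\phi,\sin\phi)$ then has slope $e^{2i\phi}$, so in an occurrence $(q,p,q')$ of $\alpha$, the lines $pq$ and $pq'$ are the two sides of a corner, in some order.

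Suppose first that one of these lines, say $\ell=pq$, contains more than $n^{1/2}$ points of $P$. By \eqref{eq:rich} there are $O(n)$ choices for $(q,\ell)$. There are at most $n$ choices for $q'$, and then at most two for $p$. This accounts for $O(n^2)$ occurrences.

Now let $2\le r\le R\le n^{1/2}$ be powers of two. Consider the corners for which the numbers of points on the two sides lie in $[r,2r)$ and $[R,2R)$, in some order. With $\varepsilon(r)=\exp(-c\sqrt{\log\min\{r,n/r^2\}})$, their number is $O(\varepsilon(r)n^2/r^2)$ by Theorem \ref{thm:corners}, and $O(n^2/R^2)$ by \eqref{eq:rich}. Each gives $O(rR)$ occurrences, so together they give
$$O\big(n^2\min\{\varepsilon(r)R/r,\ r/R\}\big)=O\big(n^2\,\varepsilon(r)^{1/3}(r/R)^{1/3}\big).$$
The sum over $R$ is $O(n^2\varepsilon(r)^{1/3})$. The sum over $r$ is then $O(n^2)$, since $\sum_{j\ge0}e^{-c'\sqrt j}$ converges for every $c'>0$.
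\end{proof}

Next come two results from additive combinatorics. The first is the Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.29]{TAVU}, combined with Ruzsa's inequality $|A'+A'|\le|A'+B'|^2/|B'|$.

\begin{theorem}[Balog--Szemer\'edi--Gowers]\label{thm:bsg}
Let $T\ge2$ and $q\ge1$. Let $A,B$ be subsets of an abelian group with $|A|,|B|\le Tq$. Suppose $X\subset A\times B$ satisfies $|X|\ge q^2/T$ and $|\{\xi+\zeta:(\xi,\zeta)\in X\}|\le Tq$. Then there is $A'\subset A$ with $|A'|\ge T^{-O(1)}q$ and $|A'+A'|\le T^{O(1)}|A'|$.
\end{theorem}

\begin{theorem}[Gowers--Green--Manners--Tao, {\cite[Theorem 1.3]{GGMT}}]\label{thm:pfr}
Let $T\ge2$, and let $A$ be a finite nonempty subset of a vector space over $\QQ$ with $|A+A|\le T|A|$. Then there is $A'\subset A$ with $|A'|\ge T^{-O(1)}|A|$ such that $A'-A'$ spans a subspace of dimension $O(\log T)$.
\end{theorem}

The statement in \cite{GGMT} is for subsets of $\ZZ^D$. This is the same thing, as the group generated by $A$ is free abelian of finite rank. Our last tool is a simple $\varepsilon$-net construction for discs.

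\begin{prop}\label{prop:net}
Let $S$ be a finite set, let $f:S\to\CC$, and let $1<J\le|S|$. Then there are a nonempty set $Z\subset\CC$ with $|Z|\le J$ and a partition of $S$ into parts of size at most $|S|/J$ such that, for every disc $D$ disjoint from $Z$, the set $f^{-1}(D)$ lies within one part.
\end{prop}

\begin{proof}
Any two preimages of discs are nested or disjoint. Call such a preimage heavy if it has more than $|S|/J$ elements; $S$ itself is one. The minimal heavy sets are disjoint, so there are at most $J$ of them. Pick an element of each, and let $Z$ consist of the images of these elements. The preimage of a disc that misses $Z$ is then not heavy. Take as parts the maximal nonempty sets among these preimages, and make each remaining element a part by itself.
\end{proof}

\section{The Upper Bound}\label{sec:main}

We first describe the argument informally. Suppose that there are nearly $n^2/r^2$ rich corners, and cut $P$ along the translates of a box, that is, a product of two discs. If a translate holds a fraction $m$ of $P$, then Szemer\'edi--Trotter shows that a typical rich line has at most about $\sqrt m\,r$ points in it. The sides of parallel corners form a grid, and this gives the reverse inequality. Because $\|\theta\|=2$, both inequalities hold for boxes of two different shapes. Comparing the shapes shows that halving the radius of a box does not greatly reduce its share of $P$. Thus $P$ must split up gradually, over many scales. On the other hand, at a suitable scale the occupied boxes have three small projections, so many of them lie in a rational subspace of low dimension. Since $\|\cdot\|$ is trivial on $\QQ$, such a subspace involves only a few scales, and we reach a contradiction.

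\begin{proof}[Proof of Theorem \ref{thm:corners}]
In this proof, ``corner'' always means $r$-rich corner. Put $K=n/r^2$, and let $L$ be the set of all sides of corners. A corner is determined by its apex and first side, and also by its apex and second side. By \eqref{eq:rich} there are $O(nK)$ corners, and
\begin{equation}\label{eq:L}
|L|=O(nK/r),\qquad (n|L|)^{2/3}=O(nK).
\end{equation}

We will find absolute constants $C_1$ and $M_0$ for which the following situation is impossible: $M\ge M_0$, there are at least $nK/M$ corners, and
$$\min\{r,K\}\ge\eta^{-4},\qquad\text{where }\eta=\exp(-C_1\log^2M).$$
This suffices. Indeed, take $M=\exp\big(\sqrt{\log\rho/(4C_1)}\big)$, and use the bound $O(nK)$ if $M<M_0$. So suppose that we are in this situation.

We write $X\lesssim Y$ or $Y\gtrsim X$ if $X\le M^CY$ for an absolute constant $C$ \emph{that does not depend on $C_1$}, and $X\approx Y$ if $X\lesssim Y\lesssim X$. A set of corners is \emph{large} if it has $\gtrsim nK$ members. When this notation appears in the hypothesis of a claim, the exponents in the conclusion depend only on those in the hypothesis. Only a bounded number of exponents arise, and $C_1$ is chosen large compared to all of them. We then choose $M_0\ge3$ so that $C_1\log^2M\le M$ for $M\ge M_0$. Consequently $\log(1/\eta)\lesssim1$, whereas $1/\eta$, $r$ and $K$ are at least $M^{C_1}$, and so exceed every quantity $\lesssim1$ that we meet.

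The first claim records the result of applying Theorem \ref{thm:szt} to small pieces and summing.

\claim{1} Let $0<\tau\le1$.
\begin{enumerate}[(a)]
\item Suppose that $P$ is partitioned into parts of size at most $\tau n$, and that $\gamma r>1$. Then there are $O((\tau/\gamma^2+1/K)nK)$ incidences $(p,\ell)$ for which $\ell$ contains at least $\gamma r$ points from the part of $p$.
\item Let $t\ge1$, and let $P_i\subset P$ and $L_i\subset L$ satisfy $\sum|P_i|\le tn$ and $\sum|L_i|\le|L|$. Suppose that $|P_i|\le\tau n$ for all $i$, or that $|L_i|\le\tau|L|$ for all $i$. Then
$$\sum_i I(P_i,L_i)=O\big(t(\tau^{1/3}+1/K+1/r)nK\big).$$
\item For any large set of corners, there are $\gtrsim n$ points that are each the apex of $\gtrsim K$ of its members.
\end{enumerate}

\begin{proof}
For (a), apply \eqref{eq:rich} to each part and sum, obtaining $O(\tau n^2/(\gamma r)^2+n)$. For (b), put $x_i=|P_i|/n$ and $y_i=|L_i|/|L|$. In the first case H\"older's inequality gives
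$$\sum x_i^{2/3}y_i^{2/3}\le\tau^{1/3}\sum x_i^{1/3}y_i^{2/3}\le\tau^{1/3}t,$$
and the second case is similar. Now use Theorem \ref{thm:szt} and \eqref{eq:L}. For (c), suppose that the set has $\delta nK$ members, and let $A$ consist of the points that are the apex of at least $\delta K/2$ of them. Then $I(A,L)\ge\delta nK/2$, and (b) applied to the single pair $(A,L)$ gives $|A|\gtrsim n$.
\end{proof}

We mostly use (b) with $t=1$ in the following way. The $P_i$ partition $P$, each line selects at most one part, and $L_i$ is the set of lines that select $P_i$. The roles of points and lines may also be exchanged.

\claim{2} Let $s_0\in\CC$ and $\delta\gtrsim1$. There is a set $\Sigma$ of $\lesssim1$ real numbers such that, for all but at most $\delta nK$ incidences $(p,\ell)\in P\times L$, the slope $s$ of $\ell$ satisfies $\|s-s_0\|\in\Sigma$.

\begin{proof}
Let $J\lesssim1$ be a large integer, to be chosen. Apply Proposition \ref{prop:net} to $P$ with each of the functions $f(x,y)=y-s_0x$ and $g(x,y)=x$. This gives sets $Z_f,Z_g$ and two partitions of $P$. For $p\in P$, let
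$$\Phi(p)=\left\{\frac{\|f(p)-z\|}{\|g(p)-z'\|}:z\in Z_f,\ z'\in Z_g,\ z'\ne g(p)\right\},$$
so that $|\Phi(p)|\le J^2$.

Let $\ell\in L$ have slope $s\ne s_0$. Both $f$ and $g$ map $\ell$ bijectively onto $\CC$, and $f(q)-f(q')=(s-s_0)(g(q)-g(q'))$ for $q,q'\in\ell$. Measure distance on $\ell$ by $\|g(q)-g(q')\|$. Among the pairs $u,u'\in\ell$ with $f(u)\in Z_f$ and $g(u')\in Z_g$, choose one whose distance $b$ is least. If $b>0$, then $g$ maps the points of $\ell$ at distance less than $b$ from $u$ onto a disc that misses $Z_g$. Those that belong to $P$ therefore lie in one part of the partition for $g$. In the same way, the points of $P\cap\ell$ at distance less than $b$ from $u'$ lie in one part of the partition for $f$. Every other $p\in P\cap\ell$ is equally far from $u$ and $u'$, by the ultrametric inequality; this is also true if $b=0$. Unless $p=u'$, it follows that
$$\|s-s_0\|=\frac{\|f(p)-f(u)\|}{\|g(p)-g(u')\|}\in\Phi(p).$$
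So on each line with $s\ne s_0$, the relation $\|s-s_0\|\in\Phi(p)$ fails only on one part of each partition and at one further point. By Claim 1(b) and \eqref{eq:L}, these failures amount to $O((J^{-1/3}+1/K+1/r)nK)$ incidences.

For $\lambda>0$, let $P_\lambda=\{p\in P:\lambda\in\Phi(p)\}$, and let $L_\lambda$ be the set of lines in $L$ with $\|s-s_0\|=\lambda$. Then $\sum|P_\lambda|\le J^2n$. Let $\Sigma$ consist of $0$ and the at most $J^9$ values of $\lambda$ with $|L_\lambda|>|L|/J^9$. By Claim 1(b),
$$\sum_{\lambda\notin\Sigma}I(P_\lambda,L_\lambda)=O\big((1/J+J^2/K+J^2/r)nK\big).$$
For a suitable $J\lesssim1$, the two error terms add up to at most $\delta nK$.
\end{proof}

We now choose coordinates in which the first sides are shallow and the second sides are steep. Corners keep their apexes and sides under this change. In particular, it remains true that two corners have parallel first sides exactly when they have parallel second sides (a line counts as parallel to itself). We call such corners \emph{parallel}.

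\claim{3} After an invertible linear change of coordinates, there are sets of corners $E_1,E_2$ and a set $P_0\subset P$ with the following properties.
\begin{enumerate}[(i)]
\item We have $|P_0|\gtrsim n$, and every point of $P_0$ is the apex of $\gtrsim K$ corners from each of $E_1$ and $E_2$.
\item The first and second sides of any corner in $E:=E_1\cup E_2$ are level sets of forms $\psi=y-\sigma x$ and $\varphi=x-\omega y$ respectively, where $\|\sigma\|\le1$ and $\|\omega\|\le1/2$.
\item If $\sigma_1$ and $\sigma_2$ are the values of $\sigma$ for a corner in $E_1$ and a corner in $E_2$, then $\|\sigma_1-\sigma_2\|=1$.
\end{enumerate}

\begin{proof}
By Claim 2 with $s_0=0$ and $\delta=1/(2M)$, there is a large set of corners $(p,s)$ on which $\|s\|$ has a constant value $\lambda>0$. By Claim 1(c), it has a large subset $E_0$ in which every apex occurs exactly $k$ times, for some integer $k$ with $K\lesssim k\le K$. In particular $|L|\gtrsim K$.

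Apply Proposition \ref{prop:net} to $L$ and the slope function, obtaining a set $Z$ with $|Z|\le J$ and a partition of $L$. Let each apex select a part that contains as many as possible of its $k$ first sides. By Claim 1(b), we can choose $J\lesssim1$ so that at most half of the corners in $E_0$ have their first side in the part selected by their apex. Hence there are at least $k|E_0|/2$ ordered pairs $(p,s),(p,s')\in E_0$ with a common apex and with first sides in different parts. For such a pair, the closed disc of radius $\|s-s'\|$ about $s$ must contain some $s_0\in Z$, and then
$$\|s-s'\|=\max\{\|s-s_0\|,\|s'-s_0\|\}.$$

Apply Claim 2 to every $s_0\in Z$, with $\delta=|E_0|/(8JnK)$. At most $|E_0|/8$ corners are exceptional for some $s_0$, and they occur in at most $k|E_0|/4$ pairs. On the other pairs, $(s_0,\|s-s'\|)$ takes $\lesssim1$ values. We may therefore fix $s_0\in\CC$, $u\in\CC\setminus\{0\}$ and a collection of $\gtrsim nK^2$ pairs satisfying
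$$\|s-s'\|=\max\{\|s-s_0\|,\|s'-s_0\|\}=\|u\|.$$
Since $\|s\|=\|s'\|=\lambda$, we have $\|u\|\le\lambda$ and $\|s_0\|\le\lambda$. Thus $\|\theta s-s_0\|=\|\theta s'-s_0\|=2\lambda\ge2\|u\|$. Pass to the coordinates $(x,(y-s_0x)/u)$, in which a slope $s$ becomes $(s-s_0)/u$. Every corner occurring in our pairs now satisfies (ii), and the two values of $\sigma$ in a pair lie in different open discs of radius $1$.

Color these discs independently and uniformly with the colors $1$ and $2$. Let $E_i$ be the set of corners that occur in our pairs and have $\sigma$ in a disc of color $i$. Then (iii) holds, and for some coloring at least a quarter of the pairs belong to $E_1\times E_2$. If $k_i(p)$ is the number of corners in $E_i$ with apex $p$, then $\sum_pk_1(p)k_2(p)\gtrsim nK^2$ and $k_i(p)\le K$. This gives (i).
\end{proof}

Next we define the boxes. For $\kappa\in\{1,2\}$, consider the ultrametric
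$$d_\kappa\big((x,y),(x',y')\big)=\max\{\|x-x'\|,\ \|y-y'\|/\kappa\}.$$
The \emph{$\kappa$-box} $Q_\kappa(p,a)$ is the closed ball of radius $a>0$ about $p$ in this metric. It is a translate of the additive group $\{\|x\|\le a\}\times\{\|y\|\le\kappa a\}$. For fixed $\kappa$, any two boxes are nested or disjoint.

Suppose that two corners in $E$ have the same first side and have apexes $p,p'$. If $q$ and $q'$ lie on their respective second sides, then
\begin{equation}\label{eq:sep}
d_\kappa(q,q')\ge\|\varphi(q)-\varphi(q')\|=\|\varphi(p)-\varphi(p')\|=d_\kappa(p,p').
\end{equation}
Here the inequality uses $\|\omega\|\le1/2$, and the last equality uses $\|\sigma\|\le1$ and $\|1-\sigma\omega\|=1$.

For a corner $e\in E$ with apex $p=(x_0,y_0)$, first side $H$ and second side $V$, put
\begin{align*}
m_\kappa(p,a)&=\max\big\{\eta^4,\ |P\cap Q_\kappa(p,a)|/n\big\},\\
h(e,a)&=\max\big\{\eta^2,\ |\{(x,y)\in P\cap H:\|x-x_0\|\le a\}|/r\big\},\\
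v(e,b)&=\max\big\{\eta^2,\ |\{(x,y)\in P\cap V:\|y-y_0\|\le b\}|/r\big\}.
\end{align*}
We use the first definition for every $p\in P$. By (ii), the sets counted in $h(e,a)$ and $v(e,\kappa a)$ are exactly $P\cap H\cap Q_\kappa(p,a)$ and $P\cap V\cap Q_\kappa(p,a)$, for both values of $\kappa$.

\claim{4} Let $\kappa\in\{1,2\}$ and let $G\subset E$ be large. Suppose that each $e\in G$ is assigned a $\kappa$-box about its apex, of radius $a_e$, such that $h(e,a_e)\le h_0$ and $v(e,\kappa a_e)\le v_0$. Then $G$ contains $\gtrsim1/(h_0v_0)$ parallel corners whose boxes are pairwise disjoint.

\begin{proof}
Let $t=|G|/(2|L|)$, so that $t\gtrsim r$. Call $e\in G$ \emph{high} if at least $t$ corners $e'\in G$ have the same second side as $e$ and satisfy $a_{e'}\le a_e$. Each line is the second side of fewer than $t$ members of $G$ that are not high. So at least half of $G$ is high, and some line $H$ is the first side of at least $t$ high corners.

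Among the boxes of these corners, the maximal ones are disjoint and cover their apexes. Each contains at most $h_0r$ points of $P\cap H$, so there are at least $t/(h_0r)$ maximal boxes. Choose a corner $e_i$ for each of them, and let $a_i$ be its radius and $V_i$ its second side. Since $e_i$ is high, the same reasoning on $V_i$ gives at least $t/(v_0r)$ corners of $G$ that have second side $V_i$ and pairwise disjoint boxes of radius at most $a_i$.

For $i\ne j$, the apexes of $e_i$ and $e_j$ are more than $\max\{a_i,a_j\}$ apart. By \eqref{eq:sep}, so are any point of $V_i$ and any point of $V_j$. Hence boxes chosen along different lines $V_i$ are disjoint too. We have found at least $t^2/(h_0v_0r^2)$ corners, and they are all parallel.
\end{proof}

\claim{5} Let $\delta\gtrsim1$. For all but at most $\delta nK$ corners $e\in E$, with apex $p$, we have
\begin{equation}\label{eq:reg}
h(e,a)^2\approx v(e,\kappa a)^2\approx m_\kappa(p,a)\qquad\text{for all $a>0$ and $\kappa\in\{1,2\}$.}
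\end{equation}

\begin{proof}
Fix $\kappa$. We discard at most $\delta nK/4$ corners in each of two steps.

For each power of two $\tau\in[\eta^4,1]$, consider the sets $P\cap Q$ of size at most $\tau n$, where $Q$ is a $\kappa$-box. Since $\tau n\ge1$, the maximal ones partition $P$. Discard a corner if, for some $\tau$, one of its sides contains at least $T\sqrt\tau\,r$ points from the part of its apex. By Claim 1(a), this removes $O((T^{-2}+1/K)nK\log(1/\eta))$ corners, which is at most $\delta nK/4$ for a suitable $1\le T\lesssim1$. Given a remaining corner and any $a>0$, choose $\tau$ with $m_\kappa(p,a)\le\tau<2m_\kappa(p,a)$. Then $P\cap Q_\kappa(p,a)$ lies within the part of $p$, and so
\begin{equation}\label{eq:upper}
h(e,a)\lesssim\sqrt{m_\kappa(p,a)}\qquad\text{and}\qquad v(e,\kappa a)\lesssim\sqrt{m_\kappa(p,a)}.
\end{equation}

Next, let $T'\ge1$, and call $e\in E$ bad if $m_\kappa(p,a_e)>T'h(e,a_e)v(e,\kappa a_e)$ for some $a_e>0$. In that case $m_\kappa(p,a_e)>\eta^4$, so it is the true proportion of $P$ in the box. Also, $h(e,a_e)$ and $v(e,\kappa a_e)$ lie in $[\eta^2,\eta^{-2}]$. Suppose that more than $\delta nK/4$ corners are bad. By pigeonholing over $O(\log^2(1/\eta))$ cases, there is a large set of bad corners with $h(e,a_e)\in[h_0/2,h_0]$ and $v(e,\kappa a_e)\in[v_0/2,v_0]$. Claim 4 gives $\gtrsim1/(h_0v_0)$ disjoint boxes, each with at least $T'h_0v_0n/4$ points of $P$. Therefore $T'\le M^C$, where $C$ does not depend on $T'$. So for $T'=M^{C+1}$ there are at most $\delta nK/4$ bad corners, and we discard them.

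The corners that are left satisfy $m_\kappa(p,a)\lesssim h(e,a)v(e,\kappa a)$ for all $a$. Together with \eqref{eq:upper}, this gives \eqref{eq:reg}.
\end{proof}

Choose $\beta\gtrsim1$ so that (i) holds with the lower bounds $\beta n$ and $\beta K$. Apply Claim 5 with $\delta=\beta^2/4$, and delete the exceptional corners from $E_1$ and $E_2$. At most $\beta n/2$ points lose more than $\beta K/2$ corners, and we delete these points from $P_0$. Then (i)--(iii) still hold, and every corner in $E$ satisfies \eqref{eq:reg}.

We can now compare the two shapes of box. For $p\in P_0$, any $e\in E$ with apex $p$, and any $a>0$,
\begin{equation}\label{eq:doubling}
m_1(p,2a)\approx v(e,2a)^2\approx m_2(p,a)\approx h(e,a)^2\approx m_1(p,a).
\end{equation}
From here on we need only $\kappa=1$, and we drop it from the notation. The next step is to find one radius that suits many points.

\claim{6} There are $a>0$, a number $N$ with $1/\eta\lesssim N\lesssim1/\eta^2$, and a family $\cQ$ of boxes of radius $a$ with $N\lesssim|\cQ|\le N$, such that $|P\cap Q|\approx|P_0\cap Q|\approx n/N$ for every $Q\in\cQ$.

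\begin{proof}
For $p\in P$, let $a(p)$ be the least radius with $m(p,a(p))\ge\eta$. This exists and is positive, because boxes are closed and $\eta n>1$. List $P$ in nondecreasing order of $a(p)$, and cut the list into at most $2J$ consecutive blocks of size at most $n/J$. Let each line of $L$ select the earliest block that it meets. The corners in $E$ with apex in $P_0$ form a large set. By Claim 1(b), for a suitable integer $J\lesssim1$, at least half of them have their apex outside the block selected by their second side. Among these, take a large set $G$ whose apexes all lie in one block, and let $a$ be the least value of $a(\cdot)$ on that block.

Let $e\in G$ have apex $p$. Since $a(p)\ge a$, we have $m(p,a/2)<\eta$, and \eqref{eq:doubling} gives $m(p,a)\lesssim\eta$. Moreover, the second side of $e$ contains a point $q\in P$ with $a(q)\le a$. So it meets a box of radius $a$ that has at least $\eta n$ points of $P$, and there are at most $1/\eta$ such boxes. If two corners of $G$ have the same first side and their second sides meet the same box of radius $a$, then by \eqref{eq:sep} their apexes are at distance at most $a$. Hence, for each line $H$, the apexes of the corners in $G$ with first side $H$ lie in at most $1/\eta$ boxes of radius $a$.

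Put $t=|G|/(2|L|)\gtrsim r$. By the last paragraph, each line is the first side of at most $t$ corners $e\in G$ with $h(e,a)r\le\eta t$. So at least half of the corners in $G$ satisfy $h(e,a)\gtrsim\eta$, and for these \eqref{eq:reg} gives $m(p,a)\gtrsim\eta^2$. By pigeonholing, a large set of them satisfy $1/N\le m(p,a)\le2/N$, for some $N$ in the stated range. As $1/N>\eta^4$, these values of $m$ are true proportions. By Claim 1(c), the apexes of this large set are $\gtrsim n$ points of $P_0$. They lie in at most $N$ boxes of radius $a$, each containing between $n/N$ and $2n/N$ points of $P$. Therefore $\gtrsim N$ of these boxes contain $\gtrsim n/N$ points of $P_0$, and we take them as $\cQ$.
\end{proof}

Fix $a$, $N$ and $\cQ$, and let $W=\CC/\{z:\|z\|\le a\}$. Since $\|\cdot\|$ is trivial on $\QQ$, the group $W$ is a vector space over $\QQ$. The boxes of radius $a$ are the elements of $W^2$. A linear form whose coefficients have absolute value at most $1$ induces a map $W^2\to W$, and this applies to the forms $\psi$ and $\varphi$ of (ii).

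\claim{7} Let $i\in\{1,2\}$, and let $X\subset\cQ$ with $|X|\gtrsim N$. Then there are a corner in $E_i$, with forms $\psi$ and $\varphi$, and a set $X'\subset X$ such that $|X'|\gtrsim N$ and $|\psi(X')|,|\varphi(X')|\lesssim\sqrt N$.

\begin{proof}
Let $G$ be the set of corners in $E_i$ whose apex lies in a box of $X$. It is large by (i) and Claim 6. By \eqref{eq:reg}, there is $h_0\lesssim N^{-1/2}$ with $h(e,a),v(e,a)\le h_0$ for all $e\in G$. Put $t=|G|/(4|L|)\gtrsim r$. Discard each corner whose first side is the first side of fewer than $t$ members of $G$, and each whose second side is the second side of fewer than $t$ members of $G$. At least half of $G$ remains, and each side of a remaining corner meets at least $t/(h_0r)\gtrsim\sqrt N$ boxes of $X$.

By Claim 4, with all radii equal to $a$, there are $\gtrsim N$ parallel remaining corners with apexes in distinct boxes. Let $X'$ be the set of these boxes, and let $\psi,\varphi$ be the forms shared by these corners. The induced map $\psi$ is constant on the boxes met by any one of their first sides. So each value in $\psi(X')$ is taken on $\gtrsim\sqrt N$ boxes of $X$. Since $|X|\le N$, we get $|\psi(X')|\lesssim\sqrt N$. The second sides give the same bound for $\varphi$.
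\end{proof}

\claim{8} There is a set $Y\subset P_0$ of $\gtrsim\sqrt N$ points, lying in distinct boxes of $\cQ$, such that $d(p,q)$ takes only $O(\log M)$ values for $p,q\in Y$.

\begin{proof}
Apply Claim 7 to $\cQ$ with $i=1$, and then to the resulting set with $i=2$. We obtain $X\subset\cQ$ with $|X|\gtrsim N$ on which each of three forms
$$\psi_1=y-\sigma_1x,\qquad\psi_2=y-\sigma_2x,\qquad\varphi=x-\omega y$$
takes $\lesssim\sqrt N$ values in $W$. Here $\|\sigma_1\|,\|\sigma_2\|\le1$, $\|\sigma_1-\sigma_2\|=1$ and $\|\omega\|\le1/2$. Put
$$\xi=\frac{1-\omega\sigma_2}{\sigma_2-\sigma_1}\,\psi_1,\qquad\zeta=\frac{1-\omega\sigma_1}{\sigma_1-\sigma_2}\,\psi_2,$$
so that $\xi+\zeta=\varphi$. Both fractions have absolute value $1$. The linear map $(\xi,\zeta)$ thus has entries of absolute value at most $1$ and determinant of absolute value $1$. It is therefore an isometry for $d$, and it induces a bijection of $W^2$.

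In these coordinates $X$ is a subset of $W^2$ with $\lesssim\sqrt N$ first coordinates, second coordinates and coordinate sums. Removing at most half of $X$, we may assume that each element of $A=\xi(X)$ is the first coordinate of $\gtrsim\sqrt N$ members of $X$. Theorems \ref{thm:bsg} and \ref{thm:pfr} give $A'\subset A$ with $|A'|\gtrsim\sqrt N$ such that $A'-A'$ spans a subspace of $W$ of dimension $O(\log M)$. There are $\gtrsim N$ members of $X$ with first coordinate in $A'$, so $\gtrsim\sqrt N$ of them have the same second coordinate. Form $Y$ by choosing a point of $P_0$ in each of these last boxes.

For distinct $p,q\in Y$ we have $\|\zeta(p)-\zeta(q)\|\le a$, and so
$$d(p,q)=\|\xi(p)-\xi(q)\|>a.$$
The image of $\xi(p)-\xi(q)$ in $W$ belongs to $A'-A'$. Now, complex numbers whose absolute values are distinct and greater than $a$ have linearly independent images in $W$. Indeed, a nontrivial rational combination of them has the same absolute value as the largest number that occurs in it. So there are only $O(\log M)$ distinct distances.
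\end{proof}

It remains to compare Claim 8 with \eqref{eq:doubling}. Let $a_1<\dots<a_k$ be the nonzero distances in $Y$, where $k=O(\log M)$, and put $a_0=a$. Let $b_j=\max_{p\in Y}|Y\cap Q(p,a_j)|$, so that $b_0=1$ and $b_k=|Y|$.

Fix $j\ge1$ and $p\in Y$, and let $Q=Q(p,a_j)$. Choose points $q_1,\dots,q_l\in Y\cap Q$, one from each box of radius $a_{j-1}$ that meets $Y\cap Q$. Any two of them are at distance exactly $a_j$, so the boxes $Q(q_i,a_j/2)$ are disjoint subsets of $Q$. By \eqref{eq:doubling} and Claim 6,
$$m(q_i,a_j/2)\gtrsim m(q_i,a_j)\ge|P\cap Q|/n\gtrsim\eta^2.$$
In particular $m(q_i,a_j/2)>\eta^4$, so it is a true proportion, and each of these boxes contains $\gtrsim|P\cap Q|$ points of $P$. Hence $l\le M^C$ for an absolute constant $C$ that does not depend on $j$ or $p$, and $b_j\le M^Cb_{j-1}$. It follows that $|Y|\le M^{Ck}$, and therefore
$$\exp(C_1\log^2M)=1/\eta\lesssim N\lesssim|Y|^2\le\exp\big(O(\log^2M)\big).$$
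None of the implied constants here depends on $C_1$, so this is false once $C_1$ is large enough. This contradiction proves Theorem \ref{thm:corners}, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
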